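\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\cor}{\operatorname{cor}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Section}[2]{\par\bigskip\bigskip\noindent{\large #1.\ \ {\sc #2}}\par\nopagebreak\medskip}
\newenvironment{stm}[1]{\par\medskip\noindent{\sc #1.}\ \em}{\par\medskip}
\newcommand{\pf}{\noindent{\sc Proof.}\ }
\newcommand{\epf}{\hfill$\square$\par\medskip}
\begin{document}

\title{Reduced norms over $p$-adic curves\,: the wild case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Colliot-Th\'el\`ene, Parimala and Suresh [5] conjectured that, over the function field $F$ of a $p$-adic curve, a torsor under a semisimple simply connected group is trivial if it is trivial over the completion $F_v$ at every discrete valuation $v$. We prove this conjecture for the groups $\SL_1(A)$, with no condition on $p$ or on the central simple algebra $A$.

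Here $p$ is any prime, $k/\Q_p$ is finite, $C$ is a smooth projective connected curve over $k$, and $F=k(C)$. The torsors under $\SL_1(A)$ are classified by $F^\times/\Nrd A^\times$. Up to sign, the Rost invariant of the class of $\lambda$ is $[A]\cup(\lambda)\in H^3(F,\Q/\Z(2))$.

Merkurjev and Suslin [16, Theorem 12.2] showed that this invariant is injective if the index of $A$ is squarefree. Suslin [21] conjectured injectivity for all $A$ over fields of cohomological dimension 3, but this fails in general [5, Remark 5.1]. For our fields $F$, Parimala, Preeti and Suresh [17] proved injectivity when the period of $A$ is prime to $p$. This leaves the algebras whose index is divisible by $p^2$.

\begin{stm}{Theorem}
For any central simple $F$-algebra $A$ and $\lambda\in F^\times$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $\lambda$ is a reduced norm from $A$.
\item[\rm(ii)] $\lambda$ is a reduced norm from $A\otimes F_v$ for every discrete valuation $v$ of $F$.
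\item[\rm(iii)] $[A]\cup(\lambda)=0$ in $H^3(F,\Q/\Z(2))$.
\end{enumerate}
\end{stm}

For groups of classical type (trialitarian $D_4$ excluded), the conjecture is known when $p$ is odd and does not divide $n+1$ for any factor of type $A_n$. This is the theorem of Parimala and Suresh [18], which completes work in [8], [17] and [19]. We can remove the second condition.

\begin{stm}{Corollary}
If $p$ is odd, the conjecture holds for every semisimple simply connected $F$-group of classical type.
\end{stm}

We do not treat exceptional groups, nor types other than inner type $A$ when $p=2$.

The proof uses the completions of $F$ at all points of the Berkovich curve of $C$. Over each of them, a class of order $p$ is split by extensions of degree $p$ for which corestriction is injective on $H^3$, and this permits an induction. The divisorial valuations are dealt with in \S1 and the other ones in \S2. In \S3 the local solutions are patched together.

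Patching over such fields is due to Harbater, Hartmann and Krashen [7], and we use the covers introduced by Mehmeti [14]. The role of the non-discrete valuations is made clear in [6], and that of $SK_1$ as an obstruction to patching in [4].

\Section{1}{Discrete valuations}

In \S\S1 and 2 all Brauer classes are $p$-primary, and $K$ is a field of characteristic 0 containing a primitive $p$-th root of unity. Put $H^3(K)=H^3(K,\Q_p/\Z_p(2))$. For $\alpha\in\Br K$, let $\cN(\alpha)\subset K^\times$ be the group of reduced norms of an algebra in the class $\alpha$, and set
$$\cR(\alpha)=\{\lambda\in K^\times:\alpha\cup(\lambda)=0\}.$$
Then $\cN(\alpha)\subset\cR(\alpha)$, and $N_{L/K}\,\cN(\alpha_L)\subset\cN(\alpha)$ for $L/K$ finite. We use two general theorems.
\begin{enumerate}
\item[(a)] $\cR(\alpha)=\cN(\alpha)$ if $\alpha$ has index $p$ [16, Theorem 12.2].
\item[(b)] The norm residue maps identify $K_2^M(K)/p$ with $\Br(K)[p]$, and $K_3^M(K)/p$ with $H^3(K,\mu_p^{\otimes2})=H^3(K)[p]$ \ [16], [22].
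\end{enumerate}

\begin{stm}{Lemma 1}
Let $\beta$ have index $p$ and let $\lambda\in\cR(\alpha)\cap\cR(\beta)$. Assume that, for every splitting field $L$ of $\beta$ of degree $p$, the map $\cor:H^3(L)\to H^3(K)$ is injective and $\cR(\alpha_L)=\cN(\alpha_L)$. Then $\lambda\in\cN(\alpha)$.
\end{stm}

Indeed, by (a), $\lambda$ is a reduced norm from the division algebra of $\beta$. So $\lambda=N_{L/K}(\mu)$ for one of its maximal subfields $L$. As $\cor(\alpha_L\cup(\mu))=\alpha\cup(\lambda)=0$, we get $\mu\in\cR(\alpha_L)=\cN(\alpha_L)$. \epf

For the rest of this section $K$ is complete for a discrete valuation $v$, with prime element $\pi$. Its residue field $\kappa$ is either a $p$-adic field or a global field of characteristic $p$. Over the finite extensions of $\kappa$, period equals index and all reduced norm maps are surjective.

We view $\Br\kappa$ as a subgroup of $\Br K$. Hensel's lemma gives
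$$\OO_K^\times\subset\cN(\alpha_0)\quad\text{for }\alpha_0\in\Br\kappa.\leqno(1.1)$$
Hence the map
$$\iota:\Br(\kappa)\{p\}\to H^3(K),\qquad \iota(\alpha_0)=\alpha_0\cup(\pi),$$
does not depend on $\pi$. If $\kappa$ is $p$-adic, the residue map shows that $\iota$ is injective.

Call $\alpha$ {\em tame} if an unramified extension splits it. The tame classes are the sums $\alpha_0+(\chi,\pi)$ with $\alpha_0\in\Br(\kappa)\{p\}$ and $\chi\in H^1(\kappa,\Q_p/\Z_p)$. If $\kappa$ is $p$-adic, every class is tame. If $\kappa$ is global, then $[\kappa:\kappa^p]=p$, and two results of Kato on such residue fields apply.
\begin{enumerate}
\item[(c)] The map $\iota$ is bijective [12, \S1].
\item[(d)] A class of order $p$ which is not tame has index $p$. The residue algebra of its division algebra is a purely inseparable extension of $\kappa$ of degree $p$ [11, \S4, Lemma 5].
\end{enumerate}

\begin{stm}{Lemma 2}
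If $\kappa$ is global and $L/K$ has degree $p$ but is not unramified, then $\cor:H^3(L)\to H^3(K)$ is injective.
\end{stm}

\pf If $L/K$ is totally ramified, then $\cor(\alpha_0\cup(\pi_L))=\alpha_0\cup(N_{L/K}\pi_L)=\iota(\alpha_0)$, and (c) gives the claim.

Otherwise $L$ has residue field $\kappa^{1/p}$ and prime element $\pi$. The group $\Br(\kappa^{1/p})[p]$ is generated by the classes $(\chi,\bar u)$ with $\chi\in H^1(\kappa,\Z/p)$ and $u\in\OO_L^\times$. For these,
$$\cor\big((\chi,u)\cup(\pi)\big)=(\chi,N_{L/K}u)\cup(\pi)=\iota(\chi,\bar u^p).$$
So, on $p$-torsion, (c) identifies $\cor$ with the bijection induced by the Frobenius isomorphism $\kappa^{1/p}\to\kappa$. Injectivity on $p$-torsion suffices. \epf

\begin{stm}{Lemma 3}
$\cR(\alpha)=\cN(\alpha)$ for all $\alpha$.
\end{stm}

\pf We begin with tame $\alpha=\alpha_0+(\chi,\pi)$, where the argument is a familiar one (compare [9], [17]). Let $K_1/K$ be the unramified cyclic extension defined by $\chi$, with degree $e$ and residue field $\kappa_1$. Let $i$ be the index of $\alpha_0$ over $\kappa_1$. The division algebra of $\alpha$ has degree $ei$ and ramification index $e$ [10, Theorem 5.15]. Thus $\cN(\alpha)$ contains an element of value $i$.

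Write $\lambda\in\cR(\alpha)$ as $u(-\pi)^r$ with a unit $u$. Then
$$0=\alpha\cup(\lambda)=\iota\big(r\alpha_0-(\chi,\bar u)\big).$$
So $\kappa_1$ splits $r\alpha_0$, and $i$ divides $r$. After dividing $\lambda$ by a reduced norm we have $r=0$. Now $(\chi,\bar u)=0$, so $u$ is the norm of a unit of $K_1$. That unit lies in $\cN(\alpha_{K_1})$ by (1.1), whence $u\in\cN(\alpha)$.

In general we use induction on the least $w$ for which $p^w\alpha$ is tame, for all fields $K$ at once. Let $w\ge1$, so that $\kappa$ is global. In characteristic $p$ both $\Br(\kappa)\{p\}$ and $H^1(\kappa,\Q_p/\Z_p)$ are divisible. Hence $p^w\alpha=p\gamma$ with $\gamma$ tame. Put $\alpha'=p^{w-1}\alpha-\gamma$.

If $\beta$ is tame and $p\beta=0$, then $\alpha'+\beta$ has order $p$ and is not tame. It has index $p$ by (d). A splitting field $L$ of $\alpha'+\beta$ of degree $p$ is not unramified, and $p^{w-1}\alpha_L$ is tame. Lemmas 1 and 2 and the induction hypothesis therefore yield
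$$\cR(\alpha)\cap\cR(\alpha'+\beta)\subset\cN(\alpha).\leqno(1.2)$$

Let $P=K^{\times p}(1+\pi\OO_K)$. We claim that, for $\lambda\notin P$, the elements $\beta\cup(\lambda)$ with $\beta$ as above exhaust $H^3(K)[p]=\iota(\Br(\kappa)[p])$.
\begin{enumerate}
\item If $p\nmid v(\lambda)$, let $\beta$ run through $\Br(\kappa)[p]$.
\item Otherwise $\lambda$ is, modulo $p$-th powers, a unit $u$ with $\bar u\notin\kappa^p$. Every class in $\Br(\kappa)[p]$ is split by $\kappa^{1/p}=\kappa(\bar u^{1/p})$, and so has the form $(\chi,\bar u)$ with $p\chi=0$. Now use $(\chi,\pi)\cup(u)=-\iota(\chi,\bar u)$.
\end{enumerate}
Thus every $\lambda\notin P$ lies in some $\cR(\alpha'+\beta)$, and (1.2) shows that $\cR(\alpha)\setminus P\subset\cN(\alpha)$.

It remains to find one $\rho\in\cN(\alpha)\setminus P$, for then $\lambda\in\cR(\alpha)\cap P$ can be replaced by $\lambda\rho$. By (d), $\alpha'$ has a splitting field of ramification index 1. Repeating this step, and ending with an unramified extension, we obtain a finite splitting field $M$ of $\alpha$ of ramification index 1. On units, $N_{M/K}$ reduces to the norm of the residue field extension $\kappa_M/\kappa$. Some place of $\kappa_M$ has residue degree 1 over $\kappa$, so not all these norms are $p$-th powers in $\kappa$. This provides $\rho$. \epf

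\Section{2}{Symbols}

Assume that $k$ contains the $p$-th roots of unity. Let $v$ be a real valuation of $F$ which extends that of $k$ and whose residue field is algebraic over $\mathbb{F}_p$. In this section $K$ is the completion of $F$ at $v$, and $\Gamma$ is its value group.

By Abhyankar's inequality there are two cases. Either $\Gamma$ has rational rank 1, or $\Gamma\simeq\Z^2$ and the residue field is finite. In the second case we call $K$ {\em irrational}. A finite extension of $K$ is the completion of a finite extension of $F$, and belongs to the same case.

Put $e=pv(p)/(p-1)$. If $v(z)>e$, then $1+z$ is a $p$-th power. If $v(z)\ge e$, then $1+z$ is {\em unramified}, by which we mean that its $p$-th root generates an unramified extension. The unramified elements form a subgroup of $K^\times/K^{\times p}$ of order at most $p$, and of order $p$ if $K$ is irrational. All units are norms from unramified extensions. So, for unramified $u$, the symbol $\{u,f\}$ depends only on $v(f)$ modulo $p\Gamma$. All symbols are read modulo $p$.

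Our computations resemble those of Bloch and Kato [3, \S4]. As $\Gamma$ may be dense, we carry them out in noetherian subrings of $K$, where successive approximation stops after finitely many steps.

Every class in $K^\times/K^{\times p}$ meets $F^\times$. Given finitely many elements of $F^\times$, including $p$, choose a regular proper model of $F$ over $\OO_k$ on which their divisors have strict normal crossings (see [13]). The centre of $v$ is a closed point. Its local ring $R_0$ has parameters $x,y$ such that each given element is a unit of $R_0$ times some $x^iy^j$, with $i,j\in\Z$.

Let $t_1,\dots,t_r$ be further products $x^iy^j$ of positive value, and let $R$ be the image of
$$\widehat R_0[[T_1,\dots,T_r]]\to K,\qquad T_\nu\mapsto t_\nu.$$
We take $r=0$ unless we say otherwise. The ring $R$ is complete and local, with finite residue field and maximal ideal $\fm=(x,y,t_1,\dots,t_r)$. A {\em monomial} is a product of these generators of $\fm$. The letter $c$ denotes Teichm\"uller representatives in $R$; they are $p$-th powers.

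Let $I\subset\fm$ be an ideal generated by monomials. Approximation modulo the ideals $I\fm^d$ shows that every element of $1+I$ is a $p$-th power in $K$ times a finite product of factors $1-cm$, with monomials $m\in I$. Put $M=\langle R^\times,x,y\rangle\subset K^\times$. Let
$$S(I)=\{1+I,M\}\subset K_2^M(K)/p,\qquad T(I)=\{1+I,M,M\}\subset K_3^M(K)/p$$
be the subgroups generated by the indicated symbols. Both vanish if $I$ lies in a high power of $\fm$.

The Steinberg relation for $(1-a)/(1-ab)$ gives
$$\{1-a,1-b\}=\Big\{1-ab,\,-a\,\frac{1-b}{1-a}\Big\}\qquad(a,b\in\fm,\ a\ne0).\leqno(2.1)$$
Taking $a=cm$, we obtain
$$\{1+I,R^\times\}\subset S(I\fm).\leqno(2.2)$$
Let $I_\delta$ and $I_{\delta+}$ be the ideals generated by the monomials of value $\ge\delta$ and $>\delta$, respectively. Then $I_\delta\fm\subset I_{\delta+}$, and only finitely many monomials have value below $e$. Finally,
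$$1-cm\in K^{\times p}(1+I_{\delta+})\quad\text{if $m=m_1^p$ for a monomial $m_1$, and }0<\delta=v(m)<e.\leqno(2.3)$$
This holds because $(1-c^{1/p}m_1)^p\equiv1-cm\bmod pm_1R$, and $pm_1$ is a unit times a monomial of value $v(p)+\delta/p>\delta$.

\begin{stm}{Lemma 4}
If $K$ is not irrational, then $H^3(K)=0$. If $K$ is irrational, then $H^3(K)[p]$ has order $p$. In this case it is generated by $\{u,f,g\}$ whenever $u\notin K^{\times p}$ is unramified and $v(f),v(g)$ is a basis of $\Gamma/p\Gamma$. In both cases $\cor:H^3(L)\to H^3(K)$ is injective for all finite $L/K$.
\end{stm}

\pf Let $\xi\in H^3(K)[p]$. By (b) we can choose $R$ so that $\xi$ is a sum of symbols with entries in $M$. Since $\{x,x\}=\{-1,x\}$, and likewise for $y$, we have $\xi\in T(\fm)$. The same identities and (2.2) give $T(I)=\{1+I,x,y\}+T(I\fm)$. Iterating, $T(I)=\{1+I,x,y\}$.

We next check that $T(I_\delta)=T(I_{\delta+})$ for $0<\delta<e$. It suffices to consider $\{1-cm,x,y\}$ with $m=x^iy^j$ of value $\delta$. If $p$ divides $i$ and $j$, use (2.3). If, say, $p\nmid i$, then $\{1-cm,m\}=0$ implies
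$$i\{1-cm,x,y\}=-j\{1-cm,-1,y\}\in T(I_\delta\fm).$$
Consequently $\xi\in T(I_e)$, so that $\xi=\{u,x,y\}$ with $u$ unramified.

For such $u$, the symbol $\{u,f,g\}$ is an alternating bilinear function of $v(f),v(g)\in\Gamma/p\Gamma$. If $K$ is not irrational, then $\Gamma/p\Gamma$ is cyclic, and $H^3(K)=0$ follows. If $K$ is irrational, we see that $H^3(K)[p]$ has order at most $p$.

Now take $u,f,g$ as in the statement. The cyclic algebra $\{u,f\}$ is a division algebra with value group $\Gamma+\Z\,v(f)/p$. So $g$ is not a reduced norm from it, and $\{u,f,g\}\neq0$ by (a).

For the last assertion we may assume that $K$ is irrational. Its absolute Galois group is a closed subgroup of that of $F$, so $\mathrm{cd}_pK\le3$. Hence $\cor$ is surjective on $H^3(-,\mu_p^{\otimes2})$ [20, I, \S3.3]. Both groups have order $p$, so $\cor$ is injective on $H^3(L)[p]$, and thus on $H^3(L)$. \epf

The next lemma takes the place of (d).

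\begin{stm}{Lemma 5}
Let $K$ be irrational and $\alpha\in\Br(K)[p]$. Then either $\alpha=\{u,f\}$ with $u$ unramified, or $\alpha$ is $\{w,f\}$ or $\{1-w,f\}$, where $v(w),v(f)$ is a basis of $\Gamma/p\Gamma$. If $\alpha\ne0$, then $\cR(\alpha)\neq K^\times$.
\end{stm}

\pf Choose $R$ so that $\alpha$ is a sum of symbols with entries in $M$ and $v(M)=\Gamma$. Then $v(x),v(y)$ is a $\Z$-basis of $\Gamma$, and $M/R^\times\simeq\Gamma$. If the values of $w,f\in M$ form a basis of $\Gamma/p\Gamma$, then (2.2) gives
$$S(I)=\{1+I,w\}+\{1+I,f\}+S(I\fm).\leqno(2.4)$$
We have $\alpha\equiv i\{x,y\}\bmod S(\fm)$ for some integer $i$, and distinguish three cases.

1. {\em $p\nmid i$.} Start with $w=x^i$ and $f=y$. Suppose that $\alpha-\{w,f\}\in S(\fm^d)$, with $d\ge1$. By (2.4) this difference is $\{u_1,f\}+\{w,u_2\}$ modulo $S(\fm^{d+1})$, with $u_1,u_2\in1+\fm^d$. Then $\alpha-\{wu_1,fu_2\}\in S(\fm^{d+1})$ by (2.2). After finitely many such corrections, $\alpha=\{w,f\}$.

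2. {\em $\alpha\in S(I_e)$.} Iterating (2.4) gives $\alpha=\{u_1,x\}+\{u_2,y\}$ with $u_1,u_2\in1+I_e$. Modulo $p$-th powers, $u_1$ and $u_2$ are powers of a single unramified $u$. So $\alpha=\{u,f\}$ for some $f$.

3. {\em $\alpha\in S(\fm)\setminus S(I_e)$.} Let $m$ be the monomial of largest value $\delta$ such that $\alpha\in S(I_\delta)$. Then $0<\delta<e$, and every class in $(1+I_\delta)/(1+I_{\delta+})$ contains some $1-cm$. By (2.3) and the maximality of $\delta$, we have $\delta\notin p\Gamma$. Choose $f\in M$ so that $\delta,v(f)$ is a basis of $\Gamma/p\Gamma$. Since all symbols $\{1-cm,m\}$ vanish, (2.4) gives
$$\alpha\equiv\{1-w,f\}\bmod S(I_{\delta+}),\qquad w=cm\neq0.$$
Now enlarge $R$, taking for the $t_\nu$ the quotients $m'/m$, where $m'$ runs through finitely many monomials generating $I_{\delta+}$. In the new ring,
$$w\in mR^\times\quad\text{and}\quad\alpha-\{1-w,f\}\in S(m\fm^d)\leqno(2.5)$$
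holds with $d=1$.

Assume (2.5) for some $d\ge1$. By (2.4) there are $a,b\in\fm^d$ such that, modulo $S(m\fm^{d+1})$,
\begin{align*}
\alpha&\equiv\{1-w,f\}+\{1-wa,f\}+\{1-wb,w\}\\
&\equiv\{(1-w)(1-wa),\,f(1-b)\}.
\end{align*}
The second congruence uses $\{1-w,1-b\}\equiv\{1-wb,w\}$, which follows from (2.1) and (2.2). It also uses $\{1-wa,1-b\}\equiv0$, which follows from (2.2). Thus (2.5) holds for $d+1$, with $w(1+a-wa)$ and $f(1-b)$ in place of $w$ and $f$. Their values have not changed, and for large $d$ we reach $\alpha=\{1-w,f\}$.

We turn to the last assertion. The classes $\{u,f\}$ with $u$ unramified form a subgroup, and Lemma 4 settles its non-zero members. Let $\alpha$ lie outside this subgroup. Pick a member $\beta=\{u,t\}$ with $u\notin K^{\times p}$ and $v(t)\notin p\Gamma$. Then $\alpha-\beta$ is $\{w,f\}$ or $\{1-w,f\}$, so $\cR(\alpha-\beta)$ contains $-f$ and one of $\pm w$. One of these two elements, say $g$, has $v(g)\notin\Z v(t)+p\Gamma$. By Lemma 4, $\alpha\cup(g)=\beta\cup(g)\ne0$. \epf

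In particular, over an irrational $K$ every class of order $p$ has index $p$. By induction on the period, period equals index for all $p$-primary classes.

\begin{stm}{Lemma 6}
$\cR(\alpha)=\cN(\alpha)$ for all $\alpha$, whether or not $K$ is irrational.
\end{stm}

\pf Let $\alpha$ have period $p^n>1$, and write $p^{n-1}\alpha$ as a sum of the least possible number $s$ of symbols. We use lexicographic induction on $(n,s)$, for all fields $K$ at once. Let $\beta$ be one of these symbols. If $K$ is irrational, then $\beta=p^{n-1}\alpha$ by Lemma 5. Otherwise $H^3(K)=0$. Either way, $\cR(\alpha)\subset\cR(\beta)$. Over a splitting field of $\beta$ the pair $(n,s)$ drops, so Lemmas 1 and 4 apply. \epf

\begin{stm}{Lemma 7}
If $K$ is irrational, then $SK_1(D)=1$ for every central division $K$-algebra $D$ of degree $p^n$.
\end{stm}

\pf We follow Wang's method [23], by induction on $n$. Let $n\ge1$, put $\alpha=[D]$, and let $d\in D$ have reduced norm 1. As $SK_1(D)$ is killed by $p^n$, we may replace $K$ by an extension of degree prime to $p$. By Sylow's theorem we can thus arrange that a maximal subfield containing $d$ also contains a cyclic extension $L/K$ of degree $p$.

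Let $\sigma$ generate the Galois group of $L/K$, and let $D'$ be the centralizer of $L$ in $D$. Then $d\in D'$, and Hilbert's Theorem 90 gives $\Nrd_{D'}(d)=\sigma(z)/z$ with $z\in L^\times$.

The class $\alpha$ has period $p^n$. By Lemma 5, applied to $p^{n-1}\alpha$, some $\alpha\cup(b_0)$ has order $p^n$. By Lemma 4 this element generates $H^3(K)[p^n]$. Since $\alpha_L$ is killed by $p^{n-1}$, there is a power $b$ of $b_0$ with
$$\cor(\alpha_L\cup(z))=p\,\alpha\cup(b)=\cor(\alpha_L\cup(b)).$$
Lemmas 4 and 6 now give $z/b=\Nrd_{D'}(g)$ for some $g\in D'^\times$.

Choose $j\in D^\times$ inducing $\sigma$ on $L$ by conjugation. Then $jgj^{-1}g^{-1}$ lies in $D'$ and has the same reduced norm $\sigma(z)/z$ as $d$. By induction, these two elements differ by a product of commutators. \epf

\Section{3}{Proof of the theorem}

The implication (i)$\Rightarrow$(ii) is trivial. Next, (ii)$\Rightarrow$(iii) follows from Kato's theorem that
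$$H^3(F,\Q/\Z(2))\to\prod_vH^3(F_v,\Q/\Z(2))$$
is injective, where $v$ runs through the discrete valuations ([12, \S5]; see also [5, \S5]).

Assume (iii). It suffices to find, for each prime $l$, an extension of $F$ of degree prime to $l$ over which $\lambda$ is a reduced norm. For then, taking norms, the order of $\lambda$ in the torsion group $F^\times/\Nrd A^\times$ is prime to every $l$. We may therefore suppose that $A$ has $l$-power degree. The case $l\ne p$ is the main theorem of [17]. So let $A$ have degree $n$, a power of $p$, and let $k$ contain the $p$-th roots of unity.

Let $X$ be the Berkovich analytification of $C$ [2]. A point $s\in X$ is either a closed point of $C$ or a real valuation of $F$ extending that of $k$. Write $F_s$ for the corresponding completion. At a closed point, $F_s$ is discretely valued with $p$-adic residue field. A valuation whose residue field is transcendental over $\mathbb{F}_p$ is discrete, with global residue field. All other $F_s$ are the fields of \S2, and the irrational ones belong to the points of type 3. Hence, by Lemmas 3 and 6, $\lambda$ is a reduced norm over every $F_s$. What remains to be proved is the following.

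\begin{stm}{Proposition}
If $\lambda$ is a reduced norm from $A\otimes F_s$ for all $s\in X$, then it is a reduced norm from $A$.
\end{stm}

First fix $s\in X$. Since $A$ is dense in $A\otimes F_s$, there is an $a\in A^\times$ for which $\lambda/\Nrd(a)$ is regular and as close to 1 as we wish on some neighbourhood of $s$. There the binomial series defines an $n$-th root $\mu$ of this function, and $\lambda=\Nrd(a\mu)$.

By [14, \S2], every open cover of $X$ has a finite refinement by connected affinoid domains $U_1,\dots,U_q$ with the following property. The set $\Sigma$ of points lying in more than one $U_i$ is finite and consists of points of type 3, and each $s\in\Sigma$ lies in exactly two of the domains, say $U_{i(s)}$ and $U_{j(s)}$. Such a point $s$ is itself an affinoid domain, with algebra $F_s$.

We apply this to the neighbourhoods just found. Let $F_i$ be the field of fractions of $\OO(U_i)$; it embeds in $F_s$ for $s\in\Sigma\cap U_i$. We then have elements
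$$a_i\in A\otimes F_i\quad\text{with}\quad\Nrd(a_i)=\lambda.$$

A family $(f_i)\in\prod_iF_i$ with $f_{i(s)}=f_{j(s)}$ in $F_s$ for all $s\in\Sigma$ is a global section of $\OO(\Delta)$, where $\Delta$ is a divisor bounding its poles. By GAGA [2, \S3.4] it comes from $F$. So we must alter the $a_i$, keeping their reduced norms, until all the elements
$$g_s=a_{i(s)}^{-1}a_{j(s)}\in\SL_1(A)(F_s)\qquad(s\in\Sigma)$$
are equal to 1.

By Lemma 7, each $g_s$ is a product of commutators in $(A\otimes F_s)^\times$. By weak approximation, $A^\times$ is dense in $\prod_{s\in\Sigma}(A\otimes F_s)^\times$. So, for each index $j$, there is a product $b_j$ of commutators in $A^\times$ which is close to $g_s^{-1}$ at the points $s$ with $j(s)=j$, and close to 1 at the other points of $\Sigma$. Replacing every $a_j$ by $a_jb_j$ makes all $g_s$ as close to 1 as we wish.

Lemma 8 below then gives $g_s=h_{i(s)}^{-1}h_{j(s)}$ with $h_i\in\SL_1(A)(F_i)$. The elements $a_ih_i^{-1}$ agree on $\Sigma$, and define an element of $A$ of reduced norm $\lambda$.

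\begin{stm}{Lemma 8}
Every $(g_s)\in\prod_{s\in\Sigma}\SL_1(A)(F_s)$ sufficiently close to $1$ has the form $g_s=h_{i(s)}^{-1}h_{j(s)}$ with $h_i\in\SL_1(A)(F_i)$.
\end{stm}

\pf Choose a divisor $\Delta$ on $C$ with $H^1(C,\OO(\Delta))=0$. Our cover has no triple intersections. By GAGA, the \v{C}ech differential
$$\bigoplus_i\Gamma(U_i,\OO(\Delta))\to\bigoplus_{s\in\Sigma}F_s,\qquad(f_i)\mapsto(f_{j(s)}-f_{i(s)}),\leqno(3.1)$$
is therefore a continuous surjection of $k$-Banach spaces.

Let $e_1,\dots,e_N$ be an $F$-basis of $A$ consisting of units. For $N$-tuples $u=(u_\nu)$ in a scalar extension of $A$, consider the rational map
$$\Pi(u)=\prod_\nu e_\nu(1+u_\nu)e_\nu^{-1}(1+u_\nu)^{-1}.$$
Its values have reduced norm 1. Its differential at $0$ is $u\mapsto\sum_\nu(e_\nu u_\nu e_\nu^{-1}-u_\nu)$. The image of this differential is the space $A_0$ of elements of reduced trace 0, because $A_0$ is spanned by the additive commutators.

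Let $B$ be the Banach space of families $u=(u^{(i)})$, where $u^{(i)}$ is an $N$-tuple in $A\otimes F_i$ whose coordinates lie in $\Gamma(U_i,\OO(\Delta))$. On a small ball around $0\in B$ define
$$\Phi(u)=\big(\Pi(u^{(i(s))})^{-1}\,\Pi(u^{(j(s))})\big)_s\in\prod_{s\in\Sigma}A\otimes F_s.$$
Each $U_i$ meets $\Sigma$, as $X$ is connected. So, for small $u$, the element $h_i=\Pi(u^{(i)})$ is defined over the field $F_i$.

Let $\mathrm{pr}:A\to A_0$ be the projection along $F$, and put $\phi=\mathrm{pr}\circ\Phi$. Then $\phi(0)=0$, and by (3.1) the differential $\ell$ of $\phi$ at $0$ maps $B$ onto $\prod_sA_0\otimes F_s$. There is a constant $c_0$ with the following two properties.
\begin{enumerate}
\item Every $\eta\in\prod_sA_0\otimes F_s$ has a preimage under $\ell$ of norm at most $c_0|\eta|$. This is the open mapping theorem.
\item For small $u,u'$, the geometric series gives
$$|\phi(u)-\phi(u')-\ell(u-u')|\le c_0\max(|u|,|u'|)\,|u-u'|.$$
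\end{enumerate}
Given a small $\eta$, start at $u=0$ and repeatedly add to $u$ a preimage of $\eta-\phi(u)$ as in 1. By 2, the error decreases geometrically, and the limit satisfies $\phi(u)=\eta$ and $|u|\le c_0|\eta|$.

Take $\eta=(\mathrm{pr}\,g_s)_s$. Then $\Phi(u)_s=g_s+t_s$ with small scalars $t_s\in F_s$, and
$$0=\Nrd(g_s+t_s)-\Nrd(g_s)=t_s(n+\varepsilon_s),$$
where $\varepsilon_s\to0$ as $(g_s)\to1$. Hence $t_s=0$ once $(g_s)$ is close enough to 1. \epf

With this the proposition and the theorem are proved.

\bigskip
We finally deduce the corollary. Shapiro's lemma reduces it to absolutely almost simple groups. By the theorem and [18], only $G=\SU(A,\tau)$ is left, where $\tau$ is a unitary involution and the centre $Z$ of $A$ is a quadratic field extension of $F$. Write $w\mapsto\bar w$ for the conjugation of $Z$. Over $F$ and its extensions we have Merkurjev's formula [15]
$$\Nrd U(A,\tau)=\{w/\bar w:\ w\in\Nrd A^\times\}.\leqno(3.2)$$
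Let $Y$ be a $G$-torsor which is trivial over all $F_v$.

The division algebra of the $p$-primary part of $[A]$ has trivial corestriction to $F$, and so carries a unitary involution. A symmetric generator of one of its maximal subfields yields an extension $F'/F$ of $p$-power degree $d$ over which the index of $A$ is prime to $p$.

Over $F'$, the involution $\tau$ is adjoint to a hermitian form $h$ over a division algebra. Choose a form $h_0$ such that $h\perp h_0$ has rank prime to $p$. By [18], the $\SU(h\perp h_0)$-torsor induced by $Y$ is trivial. By Witt cancellation, the image of $Y$ in $H^1(F',U(A,\tau))$ is trivial. Since $d$ is odd, its image in $H^1(F,U(A,\tau))$ is trivial too [1].

Thus $Y$ is the coboundary of some $u\in Z^\times$ with $u\bar u=1$, and we must show that $u\in\Nrd U(A,\tau)$. The induced torsor is trivial over $F'$, so (3.2) for $h\perp h_0$ gives $u=w/\bar w$ with $w\in\Nrd(A\otimes_FF')^\times$. Taking the norm to $Z$, we get $u^d\in\Nrd U(A,\tau)$.

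On the other hand, the local triviality of $Y$ makes $u$ a reduced norm from $A$ at every discrete valuation of $Z$. The theorem, applied over $Z$, gives $u\in\Nrd A^\times$. Hence $u^2=u/\bar u\in\Nrd U(A,\tau)$ by (3.2). As $d$ is odd, $u\in\Nrd U(A,\tau)$, and $Y$ is trivial. \epf

\bigskip
{\sc References}

\begin{small}
\begin{list}{}{\setlength{\itemsep}{0pt}\setlength{\parsep}{2pt}\setlength{\leftmargin}{10mm}\setlength{\labelwidth}{8mm}}
\item[{[1]}] Bayer-Fluckiger, E. and Lenstra, H.W., {\em Forms in odd degree extensions and self-dual normal bases.} Amer. J. Math. {\bf 112} (1990), 359--373
\item[{[2]}] Berkovich, V., {\em Spectral theory and analytic geometry over non-archimedean fields.} AMS Math. Surveys and Monographs {\bf 33} (1990)
\item[{[3]}] Bloch, S. and Kato, K., {\em $p$-adic \'etale cohomology.} Publ. Math. IH\'ES {\bf 63} (1986), 107--152
\item[{[4]}] Colliot-Th\'el\`ene, J.-L., Harbater, D., Hartmann, J., Krashen, D., Parimala, R. and Suresh, V., {\em Local-global principles for constant reductive groups over semi-global fields.} arXiv:2108.12349
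\item[{[5]}] Colliot-Th\'el\`ene, J.-L., Parimala, R. and Suresh, V., {\em Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves.} Comment. Math. Helv. {\bf 87} (2012), 1011--1033
\item[{[6]}] Harbater, D., Hartmann, J., Karemaker, V. and Pop, F., {\em A comparison between obstructions to local-global principles over semi-global fields.} arXiv:1903.08007
\item[{[7]}] Harbater, D., Hartmann, J. and Krashen, D., {\em Applications of patching to quadratic forms and central simple algebras.} Invent. Math. {\bf 178} (2009), 231--263
\item[{[8]}] Hu, Y., {\em Hasse principle for simply connected groups over function fields of surfaces.} J. Ramanujan Math. Soc. {\bf 29} (2014), 155--199
\item[{[9]}] Hu, Y. and Wu, Z., {\em On the Rost divisibility of henselian discrete valuation fields of cohomological dimension 3.} arXiv:1904.03635
\item[{[10]}] Jacob, B. and Wadsworth, A., {\em Division algebras over Henselian fields.} J. Algebra {\bf 128} (1990), 126--179
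\item[{[11]}] Kato, K., {\em A generalization of local class field theory by using $K$-groups, I.} J. Fac. Sci. Univ. Tokyo {\bf 26} (1979), 303--376
\item[{[12]}] Kato, K., {\em A Hasse principle for two dimensional global fields.} J. reine angew. Math. {\bf 366} (1986), 142--183
\item[{[13]}] Lipman, J., {\em Introduction to resolution of singularities.} Proc. Sympos. Pure Math. {\bf 29} (1975), 187--230
\item[{[14]}] Mehmeti, V., {\em Patching over Berkovich curves and quadratic forms.} Compos. Math. {\bf 155} (2019), 2399--2438
\item[{[15]}] Merkurjev, A.S., {\em The norm principle for algebraic groups.} St. Petersburg Math. J. {\bf 7} (1996), 243--264
\item[{[16]}] Merkurjev, A.S. and Suslin, A.A., {\em $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.} Math. USSR Izv. {\bf 21} (1983), 307--340
\item[{[17]}] Parimala, R., Preeti, R. and Suresh, V., {\em Local-global principle for reduced norms over function fields of $p$-adic curves.} Compos. Math. {\bf 154} (2018), 410--458
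\item[{[18]}] Parimala, R. and Suresh, V., {\em Local-global principle for classical groups over function fields of $p$-adic curves.} Comment. Math. Helv. {\bf 97} (2022), 255--304
\item[{[19]}] Preeti, R., {\em Classification theorems for Hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\le3$.} J. Algebra {\bf 385} (2013), 294--313
\item[{[20]}] Serre, J.-P., {\em Galois cohomology.} Springer (1997)
\item[{[21]}] Suslin, A.A., {\em Algebraic $K$-theory and the norm-residue homomorphism.} J. Soviet Math. {\bf 30} (1985), 2556--2611
\item[{[22]}] Voevodsky, V., {\em On motivic cohomology with $\Z/l$-coefficients.} Ann. of Math. {\bf 174} (2011), 401--438
\item[{[23]}] Wang, S., {\em On the commutator group of a simple algebra.} Amer. J. Math. {\bf 72} (1950), 323--334
\end{list}
\end{small}

\end{document}
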